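\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Obs}{Obs}
\DeclareMathOperator{\len}{length}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
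\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\rt}{\widetilde{\rho}}

\title{Serre's modularity conjecture over function fields\\ in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a global function field of characteristic $p$ and $n$ an integer prime to $p$.
We determine which irreducible $n$-dimensional mod $p$ Galois representations of $F$ are
congruent to cuspidal automorphic representations. They are exactly those whose restriction to every
decomposition group lifts to characteristic $0$ with finite image of inertia.
In particular, every tamely ramified representation is automorphic.
For $n=2$ the criterion is made explicit.
The underlying lifting theorem needs no hypothesis on the image and applies to reducible
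representations as well.
\end{abstract}

\section{Introduction}
This paper is concerned with the automorphy of mod $p$ representations of the absolute Galois group
$G_F$ of a global function field $F$ of characteristic $p$.
We start from the case of coefficients of characteristic different from $p$.
For any prime $\ell$, fix an isomorphism $\mathbb{C}\cong\overline{\Q}_\ell$.
A continuous representation $\rb\colon G_F\to\GL_n(\overline{\F}_\ell)$ is called \emph{automorphic}
if there is a cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb{A}_F)$, with central character
of finite order, such that for almost all places $v$ the Satake parameters of $\pi_v$ lie in
$\overline{\Z}_\ell$ and reduce to the eigenvalues of $\rb(\Frob_v)$.
For $\ell\neq p$, the analogue of Serre's conjecture \cite{Se} formulated by B\"ockle and Khare \cite{BK}
says that every irreducible $\rb$ is automorphic. By the Langlands correspondence \cite{La}, this is a
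lifting problem. It was solved by de Jong \cite{dJ} for $n\le 2$, by B\"ockle and Khare for many
representations with large image, and by Gaitsgory \cite{Ga} for $\ell>2$.
Many reducible representations were treated by Fakhruddin, Khare and Patrikis \cite{FKP2}.

All these works exclude $\ell=p$, and two new phenomena appear in that case.
First, the literal statement is false. The curve $xy^p-x^py=1$ is a Galois covering of the affine line
with group $\SL_2(\F_p)$, and for $p\ge 7$ the resulting two-dimensional representation is not automorphic
(Example \ref{exa:Drinfeld}).
Second, the level of $\pi$ cannot be bounded in terms of the ramification of $\rb$.
Indeed, Luo and Xu \cite{LX} construct everywhere unramified two-dimensional mod $p$ representations
of a fixed $G_F$ whose geometric monodromy groups have unbounded order, whereas there are only finitely many
cuspidal representations of a given level up to twist.
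So the approach of de Jong and Gaitsgory, which rests on the finiteness of a deformation ring
of fixed level, is not available.

Our main theorem says that, once the level is allowed to grow, all obstructions are local.
By a \emph{lift} of a mod $p$ representation to $\overline{\Z}_p$ we mean a continuous homomorphism
reducing to it, with coefficients in a subring finite over $\Z_p$.

\begin{thm}\label{thm:main}
Let $\rb\colon G_F\to\GL_n(\overline{\F}_p)$ be a continuous representation, where $p\nmid n$.
The following are equivalent.
\begin{itemize}
\item[(a)] For every place $v$, the restriction of $\rb$ to the decomposition group at $v$ has a lift
to $\overline{\Z}_p$ under which inertia has finite image.
\item[(b)] The representation $\rb$ has a lift to $\overline{\Z}_p$ which is irreducible over
$\overline{\Q}_p$, has determinant of finite order, is unramified almost everywhere, and maps every
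inertia group onto a finite group.
\end{itemize}
These conditions imply that $\rb$ is automorphic. If $\rb$ is irreducible, they are equivalent to its
automorphy.
\end{thm}

\begin{cor}\label{cor:main}
\begin{itemize}
\item[i)] If $p\nmid n$, every tamely ramified $\rb\colon G_F\to\GL_n(\overline{\F}_p)$ is automorphic.
\item[ii)] Let $p$ be odd. An irreducible $\rb\colon G_F\to\GL_2(\overline{\F}_p)$ is automorphic if and only
if, at every place, the image of wild inertia has order at most $p$ and the decomposition group acts on it
through $\{\pm1\}$.
\end{itemize}
\end{cor}

One can also prescribe the inertial types of the lift at finitely many places (Theorem \ref{thm:lifting}).
As far as we know, these are the first general automorphy results for $\ell=p$.
The case $p\mid n$ is not treated here.

It is well known that some lift of $\rb$ always exists, since the fundamental group of an affine curve has
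$p$-cohomological dimension at most $1$. The whole difficulty is to make inertia finite at all places
simultaneously. Ramakrishna's method \cite{Ra} of introducing auxiliary ramification does not apply
directly: the auxiliary ramification is now wild, and a non-trivial matrix of finite order is never
$p$-adically very close to $1$. We therefore lift $\rb$ first to a power series ring $k[[t]]$ of
characteristic $p$, regarded as a quotient of the Iwasawa algebra $\cO[[T]]$.
At the auxiliary places, inertia acts, up to scalars, by pseudo-reflections whose eigenvalues are powers of
$1+T$. We make this lift rigid. A dimension count then deforms it to characteristic $0$, and we
specialize $1+T$ to a root of unity of large order.

Several ideas are borrowed. Auxiliary places which split in the residual representation were used by Hamblen
and Ramakrishna \cite{HR}. The plan of first enlarging the image, and then annihilating the obstruction group
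only up to a bounded power of the uniformizer, is due to Fakhruddin, Khare and Patrikis \cite{FKP1,FKP2}.
Presentations of global deformation rings over local ones go back to Mazur, B\"ockle and Kisin
(see \cite{Ma,Ki}), and the use of the characteristic $p$ point of weight space is familiar from
the spectral halo \cite{AIP}. The feature specific to $\ell=p$ is Proposition \ref{prop:wild}: by varying an
Artin--Schreier character at a single place, one can produce an arbitrary obstruction class.

The paper is arranged as follows. Section 2 contains the facts on Galois cohomology, and Section 3 those
on congruence subgroups of $\SL_n(k[[t]])$. The local conditions are constructed in Section 4.
In Section 5 we prove the lifting theorem, and in Section 6 we deduce the results stated above.

\bigbreak
\noindent{\bfseries Notation}\quad
Let $C$ be the smooth projective curve with function field $F$. For each place $v$, fix a decomposition
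group $G_v\subset G_F$, with inertia group $I_v$ and wild inertia group $P_v$.
Let $\nu\colon G_v\to\Z_p$ be the unramified character with $\nu(\Frob_v)=1$.
For a non-empty finite set $\Sigma$ of places, put $G_\Sigma=\pi_1(C\setminus\Sigma)$.
Homomorphisms and cocycles are continuous, and $\partial Y$ denotes the coboundary $g\mapsto Y-gY$.

In Sections 2--5 we assume $n\ge 2$ and $p\nmid n$, and put $d=n^2-1$.
Let $\cO\subset\overline{\Z}_p$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer
$\varpi$ and residue field $k$. We fix $\rb\colon G_F\to\GL_n(k)$ and let $\delta$ be the Teichm\"uller lift
of $\det\rb$. Put
\[
\Lambda=\cO[[T]],\quad A=\Lambda/\varpi=k[[t]],\quad K=k((t)),\quad
M=\mathfrak{sl}_n(A),\quad M_c=M/t^cM,
\]
where $t$ is the image of $T$. Groups act on $M$ and $M_c$ by conjugation.
An idempotent $e\in\Mat_n(A)$ of rank one gives a decomposition $M=\fl_e\oplus\fu_e$, where $\fl_e$ is the
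centralizer of $e$ and $\fu_e=eM(1-e)\oplus(1-e)Me$ has rank $2n-2$.

\section{Galois cohomology with $p$-torsion coefficients}
\subsection{Euler characteristics}
Let $V$ be a finite $\F_p[G_\Sigma]$-module. An affine noetherian scheme of characteristic $p$ has
$p$-cohomological dimension at most $1$ (\cite[Expos\'e X, Th\'eor\`eme 5.1]{SGA4}). Hence
\begin{equation}\label{eq:cd}
H^2(G_\Sigma,V)=0,\qquad H^2(G_v,V)=0.
\end{equation}
In particular, cocycles of these groups lift along surjections of such modules,
a homomorphism $G_\Sigma\to\GL_n(A/t^m)$ with determinant $\delta$ lifts to any $A/t^{m'}$ with determinant
$\delta$, and a character $G_v\to\F_p$ lifts to $\Z_p$. Put
\begin{align*}
H^2_!(V)&=\Coker\Bigl(H^1(G_\Sigma,V)\to\bigoplus_{v\in\Sigma}H^1(G_v,V)\Bigr),\\
Z^1_!(V)&=\bigl\{(z,(Y_v))\in Z^1(G_\Sigma,V)\times V^\Sigma\bigm| z|_{G_v}=\partial Y_v
\text{ for all }v\in\Sigma\bigr\}.
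\end{align*}
We write $[y]\in H^2_!(V)$ for the class of a cocycle $y$ of one of the groups $G_v$.
By \eqref{eq:cd}, the functor $H^2_!$ is right exact.

\begin{lem}\label{lem:euler}
Both groups are finite, and $\lvert Z^1_!(V)\rvert=\lvert V\rvert\cdot\lvert H^2_!(V)\rvert$.
\end{lem}

\begin{proof}
Let $j\colon C\setminus\Sigma\to C$ be the inclusion. The long exact sequence for cohomology with compact
support (\cite[Chapter II, Proposition 2.3]{Mi}) gives $H^2_!(V)=H^2(C,j_!V)$ and
$\lvert Z^1_!(V)\rvert=\lvert V\rvert\cdot\lvert H^1(C,j_!V)\rvert$.
Let $\overline{C}$ be the base change of $C$ to an algebraic closure of the field of constants.
The groups $H^i(\overline{C},j_!V)$ are finite because $C$ is proper. They vanish for $i=0$ because
$\Sigma\neq\varnothing$, and for $i\ge2$ by \cite[Expos\'e X, Corollaire 5.2]{SGA4}.
So $H^1(C,j_!V)$ and $H^2(C,j_!V)$ are the kernel and the cokernel of $\Frob-1$ on a finite group.
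\end{proof}

Suppose that $G_\Sigma$ acts on $M_c$ through a homomorphism to $\GL_n(A/t^c)$.
For each $v\in\Sigma$, let $Z_v\subset Z^1(G_v,M_c)$ be a free $A/t^c$-submodule of rank $d-s_v$
which contains the coboundaries. For $b\le c$, the module $Z_v/t^b$ embeds in $Z^1(G_v,M_b)$. We put
\begin{align*}
\Sel_b&=\bigl\{z\in Z^1(G_\Sigma,M_b)\bigm| z|_{G_v}\in Z_v/t^b\text{ for all }v\in\Sigma\bigr\},\\
\Obs_b&=\Coker\Bigl(\bigoplus_{v\in\Sigma}Z_v/t^b\to H^2_!(M_b)\Bigr).
\end{align*}
Note that $\Sel_b$ consists of cocycles rather than classes, and that $\Obs_b=\Obs_c/t^b$ by right exactness.

\begin{cor}\label{cor:count}
These modules are finite. For $1\le b\le c$ we have
\[
\dim_k t^{b-1}\Obs_b=\dim_k t^{b-1}\Sel_b-d+\sum_{v\in\Sigma}s_v.
\]
\end{cor}

\begin{proof}
Consider the triples $(z,(Y_v),(z_v))$ with $z\in Z^1(G_\Sigma,M_b)$, $Y_v\in M_b$, $z_v\in Z_v/t^b$ and
$z|_{G_v}=z_v+\partial Y_v$. They form a module isomorphic to $\Sel_b\times M_b^\Sigma$.
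This module is also an extension of $\Ker(\bigoplus Z_v/t^b\to H^2_!(M_b))$ by $Z^1_!(M_b)$.
Lemma \ref{lem:euler} therefore gives
\[
\len\Obs_b=\len\Sel_b+b\Bigl(\sum_v s_v-d\Bigr).
\]
We have $\Obs_{b-1}=\Obs_b/t^{b-1}$, and multiplication by $t$ identifies $\Sel_{b-1}$ with the
kernel of $t^{b-1}$ on $\Sel_b$. Subtracting the equality for $b-1$ from that for $b$ gives the claim.
\end{proof}

\subsection{Classes supported at one place}
\begin{prop}\label{prop:wild}
Let $x\in\Sigma$ be a place such that $G_x$ acts trivially on $V$, and let $m\in V$ generate $V$ as an
$\F_p[G_\Sigma]$-module. Then every element of $H^2_!(V)$ has the form $[\psi m]$ for a ramified character
$\psi\colon G_x\to\F_p$.
\end{prop}

\begin{proof}
It suffices to show that $\psi\mapsto[\psi m]$ is surjective on $\Hom(G_x,\F_p)$.
Indeed, this group is infinite, so the fibers are then infinite, while only $p$ characters are unramified.

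Let $\Gamma$ be the image of $G_\Sigma$ in the automorphism group of $V$.
By right exactness we may assume $V=\F_p[\Gamma]$ and $m=1$.
Let $C'\to C$ be the covering with group $\Gamma$, $F'$ its function field, and $\Sigma'$ the inverse image
of $\Sigma$. By Shapiro's lemma and Artin--Schreier theory, $H^2_!(V)$ is the cokernel of
\[
\Gamma(C'\setminus\Sigma',\cO_{C'})\longrightarrow\bigoplus_{w\in\Sigma'}F'_w/\{a^p-a\mid a\in F'_w\}.
\]
The place $x$ splits completely in $C'$. The basis vector $m$ corresponds to one point $y$ above $x$,
and our map is induced by the summand with $w=y$.
Since $C'\setminus\{y\}$ is affine, a function regular outside $\Sigma'$ can be prescribed arbitrarily
modulo the maximal ideal at all $w\in\Sigma'\setminus\{y\}$.
Every element of the maximal ideal at $w$ has the form $a^p-a$. Hence the summand at $y$ maps onto the cokernel.
\end{proof}

\section{Congruence subgroups in equal characteristic}
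Put $H_i=\Ker(\SL_n(A)\to\SL_n(A/t^i))$ and $H=H_1\rtimes\rb(G_F)\subset\GL_n(A)$.
The group $H$ will be the image of our lift to $A$.
Since $p\nmid n$, the Lie algebra $\mathfrak{sl}_n$ is perfect, contains no non-zero scalar, and is an
absolutely irreducible representation of the algebraic group $\SL_n$.

\begin{lem}\label{lem:generation}
A closed subgroup of $H$ which surjects onto $H/H_2$ is equal to $H$.
In particular, $H$ is topologically finitely generated.
\end{lem}

\begin{proof}
The commutator map $H_1/H_2\times H_i/H_{i+1}\to H_{i+1}/H_{i+2}$ is the bracket of $\mathfrak{sl}_n(k)$,
whose values generate the target. The claim follows by induction on $i$.
\end{proof}

\begin{lem}\label{lem:span}
There is $c_0\ge0$ such that the additive group generated by $\Ad(H_1)$ contains $t^{c_0}\End_A(M)$.
\end{lem}

\begin{proof}
Take the matrix units $E=E'=E_{12}$ if $p$ is odd, and $E=E_{12}$, $E'=E_{13}$ if $p=2$ (then $n\ge3$).
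The operator $\phi(X)=EXE'+E'XE$ does not kill $E_{21}$. For $a,b\in tA$ we have
\[
\Ad(1+aE+bE')-\Ad(1+aE)-\Ad(1+bE')+1=-ab\,\phi.
\]
So the ring generated by $\Ad(H_1)$ contains $t^2\mathcal{A}\phi\mathcal{A}$, where $\mathcal{A}$ is the
$A$-span of $\Ad(H_1)$. As $H_1$ is Zariski dense in $\SL_n$ over $K$, Burnside's theorem gives
$\mathcal{A}\otimes K=\End_K(M\otimes K)$. This algebra is simple, so the ideal $\mathcal{A}\phi\mathcal{A}$
is an $A$-lattice in it.
\end{proof}

The next statement is an infinitesimal rigidity property of the kind studied in \cite{Pi}.
Some condition at an element $\tau$ is needed, in order to exclude the cocycle $g\mapsto(dg/dt)g^{-1}$.

\begin{prop}\label{prop:rigidity}
Put $e=E_{11}$, $\tau=(1+t)^{-1/n}(1+te)\in H_1$, and
\[
\mathcal{Z}_c=\bigl\{z\in Z^1(H,M_c)\bigm| z(\tau)\in\fu_e/t^c\bigr\}.
\]
There is $c_1\ge1$ such that $\dim_k t^{c_1-1}\mathcal{Z}_{c_1}\le d$.
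\end{prop}

\begin{proof}
The module $t^{c-1}\mathcal{Z}_c$ is isomorphic to the image of $\mathcal{Z}_c$ in $\mathcal{Z}_1$.
The $\mathcal{Z}_c$ are finite by Lemma \ref{lem:generation}. So for large $c$ this image equals the image of
$\varprojlim\mathcal{Z}_c$, which is a finite free $A$-module. It suffices to show that the latter has rank at
most $d$. We prove that a cocycle $z\colon H\to M\otimes K$ with $z(\tau)\in\fu_e\otimes K$ is a coboundary.

Put $\lambda=1+t$. Decompose $M\otimes K=\fu^-\oplus\fl\oplus\fu^+$ into the eigenspaces of $\Ad\tau$ for
the distinct eigenvalues $\lambda^{-1}$, $1$, $\lambda$. Correspondingly $H_1=U^-LU^+$, where
$U^\pm=H_1\cap(1+\fu^\pm)$ and $L$ is the centralizer of $\tau$ in $H_1$.
We use two facts: $[X,Y]\neq0$ for non-zero $X\in\fu^+$ and $Y\in\fu^-$, and
$\ad\colon\fl\to\End_K(\fu^\pm)$ is bijective.
After subtracting a coboundary we have $z(\tau)=0$, and thus $z(\tau g\tau^{-1})=\Ad(\tau)z(g)$.
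In particular $z(L)\subset\fl$.

For $1+X\in U^+$, write $z(1+X)=z_-(X)+z_0(X)+z_+(X)$ according to the decomposition above.
Replacing $X$ by $\lambda X$ multiplies the three terms by $\lambda^{-1}$, $1$, $\lambda$.
As $U^+$ is commutative,
\begin{equation}\label{eq:comm}
\bigl(\Ad(1+X)-1\bigr)z(1+X')=\bigl(\Ad(1+X')-1\bigr)z(1+X).
\end{equation}
For $X'=\lambda X$, the $\fl$-component of \eqref{eq:comm} reads $(\lambda-\lambda^{-1})[X,z_-(X)]=0$.
Hence $z_-=0$. Then $z_0$ is additive, so $z_0(tX')=z_0(\lambda X')-z_0(X')=0$.
Now \eqref{eq:comm}, with $tX'$ in place of $X'$, gives $[tX',z_0(X)]=0$ for all $X'$. Hence $z_0=0$.
We have shown $z(U^+)\subset\fu^+$, and in the same way $z(U^-)\subset\fu^-$.

The map $z_+$ is additive and continuous, and commutes with $t$.
So it extends to an $\F_p((t))$-linear endomorphism $f$ of $\fu^+$.
For $l\in L$, the cocycle relation for $l(1+X)=(1+\Ad(l)X)l$ gives
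\begin{equation}\label{eq:levi}
f-\Ad(l)\,f\,\Ad(l)^{-1}=\ad z(l)\quad\text{on }\fu^+.
\end{equation}
Write $f=\sum f_\sigma$, where $\sigma$ runs over $\mathrm{Gal}(K/\F_p((t)))$ and $f_\sigma$ is
$\sigma$-semilinear. The right hand side of \eqref{eq:levi} is $K$-linear, and $L$ induces on $\fu^+$ all
homotheties by $a\in1+tA$. So $(1-a/\sigma(a))f_\sigma=0$ for $\sigma\neq1$, and $f$ is $K$-linear.
Thus $f=\ad Y_0$ with $Y_0\in\fl$. After subtracting $\partial Y_0$, which vanishes at $\tau$, we have $f=0$.
Then $z$ vanishes on $U^+$, and on $L$ by \eqref{eq:levi}.

It follows that $z(H_1)=z(U^-)\subset\fu^-$. For $1+X\in U^+$ and $u\in U^-$, the $\fl$-component of
$z((1+X)u)$ is $[X,z(u)]$. Hence $z(u)=0$, and $z$ vanishes on $H_1$.
Since $H_1$ is normal in $H$, all values of $z$ lie in $(M\otimes K)^{H_1}=0$.
\end{proof}

\section{Local conditions}
\subsection{Regular lifts and their depth}
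\begin{defn}
A \emph{local condition} at $v$ consists of a quotient $\overline{G}_v$ of $G_v$ through which $\rb|_{G_v}$
factors, topological generators $\gamma_1,\ldots,\gamma_a$ of $\overline{G}_v$, and a closed subscheme
$\cX\subset(\GL_{n,\Lambda})^a$ stable under conjugation, subject to the following requirement.
If $B$ is a complete noetherian local $\Lambda$-algebra with residue field $k$, then every point of $\cX(B)$
lifting $(\rb(\gamma_j))_j$ is the tuple of values of a homomorphism $\overline{G}_v\to\GL_n(B)$ with
determinant $\delta$. We call these homomorphisms the \emph{lifts in} $\cX(B)$.

A lift $\rho_v\in\cX(A)$ is \emph{regular} if, at the corresponding $K$-point, $\cX$ is flat over $\Lambda$ and
$(\cX\otimes_\Lambda K)_{\mathrm{red}}$ is smooth of dimension $d$ over $K$.
\end{defn}

Let $\rho_v$ be regular. A tangent vector to $(\cX\otimes K)_{\mathrm{red}}$ at $\rho_v$ becomes, after
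scaling, a lift $(1+\varepsilon z)\rho_v$ over $A[\varepsilon]/(\varepsilon^2)$.
So the tangent space is a $d$-dimensional subspace of $Z^1(G_v,M)\otimes K$.
We write $Z(\rho_v)$ for its intersection with $Z^1(G_v,M)$.
This is a free $A$-module of rank $d$ which contains the coboundaries, and $Z(\rho_v)/t^c$ embeds in
$Z^1(G_v,M_c)$.

\begin{defn}\label{defn:depth}
Let $i\ge1$. A regular lift $\rho_v$ has \emph{depth at most $i$} if there is a lift
$\rt=(1+t^i\theta)\rho_v$ in $\cX(A[[u_1,\ldots,u_d]])$ with the following properties:
\begin{itemize}
\item $\theta\colon G_v\to\Mat_n(A[[u]])$ has the form $\sum_ju_jz_j+(\text{terms of degree}\ge2\text{ in }u)$,
where $z_1,\ldots,z_d$ are linearly independent modulo $t$;
\item the specialization $\rt(u)$ is regular for every $u\in(tA)^d$.
\end{itemize}
We call $\rt$ a \emph{chart}.
\end{defn}

Depth is preserved under conjugation by $H_1$. Depth at most $i$ implies depth at most $i+1$, by the
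substitution $u\mapsto tu$.

\begin{lem}\label{lem:chart}
In the situation of Definition \ref{defn:depth}, let $c\ge1$ and $u\in t^cA^d$.
\begin{itemize}
\item[i)] The module $Z(\rt(u))$ has a basis congruent to $z_1,\ldots,z_d$ modulo $t^c$.
\item[ii)] For $b\ge c$ and $w\in A^d$, we have
$\rt(u+t^bw)\equiv\bigl(1+t^{i+b}\sum_jw_jz_j\bigr)\rt(u)\pmod{t^{i+b+c}}$.
\end{itemize}
\end{lem}

\begin{proof}
Since $A[[u]]$ is reduced, the cocycles $t^{-i}(\partial\rt/\partial u_j)(u)\,\rt(u)^{-1}$ belong to
$Z(\rt(u))$. They are congruent to $z_j$ modulo $t^c$, so they form a basis.
Part ii) follows from $\theta(u+t^bw)-\theta(u)\equiv t^b\sum_jw_jz_j\pmod{t^{b+c}}$ and
$\rt(u)\equiv\rho_v\pmod{t^c}$.
\end{proof}

\subsection{Prescribed inertial types}
\begin{prop}\label{prop:type}
Let $r_v\colon G_v\to\GL_n(\cO)$ be a lift of $\rb|_{G_v}$ with determinant $\delta$ such that $r_v(I_v)$ is
finite. After a sufficiently large finite unramified extension of $\cO$, there is a local condition $\cX_v$
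with the following properties.
\begin{itemize}
\item[i)] Every lift in $\cX_v$ with values in $\overline{\Z}_p$ has restriction to $I_v$ isomorphic to
$r_v|_{I_v}$ over $\overline{\Q}_p$.
\item[ii)] There is a regular lift $\rho_v\in\cX_v(A)$ of finite depth.
\end{itemize}
\end{prop}

\begin{proof}
Put $J=r_v(I_v)$. The group $\overline{G}_v=G_v/\Ker(r_v|_{I_v})$ is the profinite completion of a group
$\Delta=J\rtimes\Z$. Consider the $\cO$-scheme of homomorphisms $\Delta\to\GL_n$ with determinant $\delta$.
At a point of characteristic $0$ we have $H^2(\Delta,\mathfrak{sl}_n)=0$, and $H^1(\Delta,\mathfrak{sl}_n)$ and
$H^0(\Delta,\mathfrak{sl}_n)$ have the same dimension. So the generic fiber is smooth of pure dimension $d$.
Let $\mathcal{Y}$ be the scheme-theoretic closure of its connected component containing $r_v$, and put
$\cX_v=\mathcal{Y}\otimes_\cO\Lambda$. The character of $J$ is constant on this component, which gives i).

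The scheme $\mathcal{Y}$ is flat over $\cO$. Its reduced special fiber has pure dimension $d$, contains
$\rb|_{G_v}$, and is generically smooth because $k$ is perfect. Choose in it an irreducible curve through
$\rb|_{G_v}$ which meets the smooth locus. Completing its normalization at a point above $\rb|_{G_v}$ and
enlarging $k$, we get a regular lift $\rho_v\in\cX_v(A)$.

Let $z_1,\ldots,z_d$ be a basis of $Z(\rho_v)$. By the implicit function theorem over $K$, the variety
$(\cX_v\otimes K)_{\mathrm{red}}$ is parametrized near $\rho_v$ by convergent power series in
$s_1,\ldots,s_d$ whose terms of degree at most $1$ are $(1+\sum s_jz_j)\rho_v$.
There is a constant $\kappa\ge0$ such that the coefficients in degree $b$ have valuation at least $-\kappa b$.
Put $s=t^iu$ with $i\ge2\kappa$. Then all non-constant terms are divisible by $t^i$.
If $i$ is large, all specializations lie in the smooth locus, and we obtain a chart.
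\end{proof}

\subsection{Auxiliary places}
Let $x$ be a place with $\rb(G_x)=1$, and $\psi\colon G_x\to\Z_p$ a character whose reduction modulo $p$ is
ramified. Then $(\psi,\nu)$ maps $G_x$ onto $\overline{G}_x=\Z_p^2$. Let $\gamma_1,\gamma_2$ be the standard
basis. For a power $q\ge1$ of $p$, put $\lambda=(1+T)^q\in\Lambda$. We define $\cX(\psi,q)$ as the scheme of
pairs $\bigl(\lambda^{-1/n}(1+N),\Phi\bigr)$ such that
\[
\textstyle\bigwedge^2N=0,\qquad\tr N=\lambda-1,\qquad\Phi N=N\Phi,\qquad\det\Phi=1.
\]
This is a local condition, which we call \emph{auxiliary}.
If $\lambda$ is specialized to a $p$-power root of unity different from $1$, then $N$ is diagonalizable,
and the image of $I_x$ is finite of the same order as $\lambda$.

\begin{prop}\label{prop:aux}
Let $1\le i\le q$, and let $N_0\in\Mat_n(A)$ be a matrix of rank one which is non-zero modulo $t$ and has
trace $t^{q-i}$. Then $(N,\Phi)=(t^iN_0,1)$ defines a regular lift $\rho_x\in\cX(\psi,q)(A)$ of depth at
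most $i$.

If $i=q$, so that $e=N_0$ is an idempotent, then $z(\gamma_1)\in\fu_e$ for every $z\in Z(\rho_x)$, and
\[
\rho_x\equiv1+t^q\psi\cdot(e-1/n)\pmod{t^{2q}},\qquad
Z(\rho_x)/t^q=\psi\cdot(\fu_e/t^q)\oplus\nu\cdot(\fl_e/t^q).
\]
\end{prop}

\begin{proof}
Let $\mathcal{N}$ be the $\Z_p$-scheme of matrices of rank exactly one.
The trace $\mathcal{N}\to\mathbb{A}^1$ is smooth of relative dimension $2n-2$.
On $\mathcal{N}$ the operator $\ad N$ has constant rank $2n-2$, so the centralizer of $N$ in $\Mat_n$ is a
subbundle. Its unit group is smooth and contains the scalars. As $p\nmid n$, the centralizer of $N$ in $\SL_n$
is a smooth group scheme over $\mathcal{N}$ of relative dimension $(n-1)^2$.
Hence $\cX(\psi,q)$ is smooth over $\Lambda$ of relative dimension $d$ wherever $N\neq0$.
This gives the regularity.

Choose formal coordinates $u'$ along the section $N_0$ of the smooth $A$-scheme of rank one matrices of trace
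$t^{q-i}$, and let $N_0(u')$ be the universal matrix. Choose formal coordinates $u''$ along the unit section of
its centralizer in $\SL_n$, and let $\Phi(u',u'')$ be the universal element; thus $\Phi(u',0)=1$.
We claim that $\bigl(t^iN_0(u'),\Phi(u',t^iu'')\bigr)$ is a chart. All its specializations have $N\neq0$.
The values on $(\gamma_1,\gamma_2)$ of its cocycles $z_j$ are
\[
\Bigl(\frac{\partial N_0}{\partial u'_j}(0)\,(1+t^iN_0)^{-1},\ 0\Bigr)\quad\text{and}\quad
\Bigl(0,\ \frac{\partial\Phi}{\partial u''_j}(0)\Bigr),
\]
which are linearly independent modulo $t$. This proves the claim.

If $N_0=e$ is an idempotent, the first entries of the former pairs form a basis of $\fu_e$, and the second
entries of the latter form a basis of $\fl_e$. As $G_x$ acts trivially on $M_q$, this describes
$Z(\rho_x)/t^q$. The congruence for $\rho_x$ follows from $\lambda=1+t^q$ in $A$.
\end{proof}

\section{Lifts with finite local monodromy}
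\subsection{Statement}
\begin{thm}\label{thm:lifting}
Let $S$ be a non-empty finite set of places containing those where $\rb$ is ramified.
For $v\in S$, let $r_v\colon G_v\to\GL_n(\cO)$ be a lift of $\rb|_{G_v}$ with determinant $\delta$ such that
$r_v(I_v)$ is finite. Then there are a finite set $\Sigma\supset S$ and infinitely many pairwise non-isomorphic
irreducible lifts $\rho\colon G_\Sigma\to\GL_n(\overline{\Z}_p)$ of $\rb$ with determinant $\delta$, such that
$\rho(I_v)$ is finite for all $v$, and $\rho|_{I_v}\cong r_v|_{I_v}$ over $\overline{\Q}_p$ for $v\in S$.
\end{thm}

The proof occupies this section. We enlarge $\cO$ and fix local conditions $\cX_v$ for $v\in S$ as in
Proposition \ref{prop:type}.

\subsection{Approximate lifts}
\begin{defn}
A \emph{system of order $m$} consists of the following data:
\begin{itemize}
\item a finite set $\Sigma\supset S$, with an auxiliary local condition $\cX_x$ for each
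$x\in\Sigma\setminus S$;
\item a regular lift $\rho_v\in\cX_v(A)$ for each $v\in\Sigma$;
\item a lift $\rho\colon G_\Sigma\to\GL_n(A/t^m)$ of $\rb$ with determinant $\delta$ such that
$\rho|_{G_v}=\rho_v\bmod t^m$ for all $v\in\Sigma$.
\end{itemize}
For $c\le m$, we write $\Sel_c$ and $\Obs_c$ for the modules of \S2.1 attached to $Z(\rho_v)/t^c$.
\end{defn}

Proposition \ref{prop:type} provides a system of order $1$ with $\Sigma=S$, whose local lifts have finite depth.

\begin{lem}\label{lem:extend}
Let $i<i'\le2i$. A system of order $i$ extends to a system of order $i'$, in the following sense:
$\rho$ is lifted, the old $\rho_v$ are replaced by $H_1$-conjugates, and the lifts at the new places have depth
at most $i$.

If $i=1$, we can arrange that the new $\rho$ has image $H/H_2$, and that one new place $x_0$ carries the lift of
Proposition \ref{prop:aux} with $q=1$ and $N_0=E_{11}$.
\end{lem}

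\begin{proof}
Put $V=M_{i'-i}$. By \eqref{eq:cd}, we can lift $\rho$ to $\rho^\circ\colon G_\Sigma\to\GL_n(A/t^{i'})$ with
determinant $\delta$. For $v\in\Sigma$, define $y_v\in Z^1(G_v,V)$ by
$\rho_v\equiv(1+t^iy_v)\rho^\circ|_{G_v}$.

The $\GL_n(A)$-conjugates of $E_{12}$ span $M$ over $A$ and are stable under $A^\times$.
So they generate $M$ as an additive group. Choose finitely many of them, $m_j=g_jE_{12}g_j^{-1}$, which
generate $V$ additively. Choose distinct places $x_j\notin\Sigma$ with $\rho^\circ(G_{x_j})=1$, and let
$\Sigma'$ be the union of $\Sigma$ and these places.
Apply Proposition \ref{prop:wild} for $\Sigma'$ to the submodules of $V$ generated by the $m_j$.
By right exactness, there are ramified characters $\psi_j\colon G_{x_j}\to\F_p$ with
$\sum_v[y_v]+\sum_j[\psi_jm_j]=0$. Thus there is $\xi\in Z^1(G_{\Sigma'},V)$ such that
\[
\xi|_{G_v}=y_v+\partial Y_v\quad(v\in\Sigma),\qquad\xi|_{G_{x_j}}=\psi_jm_j
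\]
for some $Y_v\in V$. No coboundary appears at $x_j$, because $G_{x_j}$ acts trivially on $V$.

The new global lift is $(1+t^i\xi)\rho^\circ$. At $v\in\Sigma$, it agrees with the conjugate of $\rho_v$ by an
element of $H_i$ congruent to $1+t^iY_v$. At $x_j$, lift $\psi_j$ to $\Z_p$, take a power $q\ge2i$ of $p$, and
apply Proposition \ref{prop:aux} to $N_0=g_j(E_{12}+t^{q-i}E_{11})g_j^{-1}$.
The resulting lift is congruent to $1+t^i\psi_jm_j$ modulo $t^{2i}$, as required.

If $i=1$, the inertia groups at the $x_j$ generate $H_1/H_2$, so the image is $H/H_2$.
In this case we may add $m_0=E_{11}-1/n$ to the list, and use $q=1$ and $N_0=E_{11}$ at $x_0$.
\end{proof}

The central step is to make the obstruction module small.

\begin{prop}\label{prop:small}
There are integers $c\ge1$ and $q\ge2c$, and a system of order $2q$, such that all $\rho_v$ have depth at most
$q$, the image of $\rho\bmod t^2$ is $H/H_2$, and $t^{c-1}\Obs_c=0$.
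\end{prop}

\begin{proof}
Put $c=c_0+c_1$, with $c_0$ and $c_1$ as in Lemma \ref{lem:span} and Proposition \ref{prop:rigidity}.
Let $q\ge2c$ be a power of $p$ which bounds the depths of the lifts at $S$.
Apply Lemma \ref{lem:extend} along the sequence of orders $1,2,3,\ldots,q,2q$.
We get a system of order $2q$ with all depths at most $q$.
By Lemma \ref{lem:generation}, the image of $\rho$ is $H/H_{2q}$.
After conjugating the whole system by an element of $H_1$, we have $\rho_{x_0}(\gamma_1)=\tau$.
We now add one more set of places.

\medskip
\noindent\emph{Choice of the places.}
Let $z\in\Sel_{c_1}$ be a cocycle which does not vanish on $\Ker\rho$.
By the Chebotarev density theorem, there are infinitely many places $x\notin\Sigma$ with $\rho(G_x)=1$ and
$z(\Frob_x)\neq0$. The matrix $z(\Frob_x)$ is then not scalar. So it fails to commute with some idempotent
$e_x$ of rank one, of the form $E_{ii}$ or $E_{ii}+E_{ij}$.
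Choose one pair $(x,e_x)$ for each such $z$, with distinct places, and let $Q$ be the finite set of places
chosen. Put $\Sigma'=\Sigma\cup Q$ and $s=(2n-2)\lvert Q\rvert$.

For $b\le q$, let $\Sel'_b$ and $\Obs'_b$ be the modules attached to $\Sigma'$, to $Z(\rho_v)/t^q$ for
$v\in\Sigma$, and to $\nu\cdot(\fl_{e_x}/t^q)$ for $x\in Q$.
An element $z\in\Sel'_{c_1}$ is unramified at $Q$, so it lies in $\Sel_{c_1}$.
By the choice of $Q$, it vanishes on $\Ker\rho$. It therefore comes from a cocycle of $H/H_{2q}$, and we may
regard it as a cocycle of $H$. The condition at $x_0$ shows that this cocycle lies in $\mathcal{Z}_{c_1}$.
Proposition \ref{prop:rigidity} and Corollary \ref{cor:count} now give
\[
\dim_kt^{c_1-1}\Obs'_{c_1}=\dim_kt^{c_1-1}\Sel'_{c_1}-d+s\le s.
\]
Since $\Obs'_{c_1}=\Obs'_q/t^{c_1}$, Nakayama's lemma shows that $t^{c_1-1}\Obs'_q$ is generated by $s$
elements. Lift them to elements $\omega_{x,j}\in H^2_!(M_q)$, indexed by $x\in Q$ and $1\le j\le2n-2$.
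Here and below, $H^2_!$ refers to $\Sigma'$.

\medskip
\noindent\emph{Choice of the characters.}
For $x\in Q$, put $m_x=e_x-1/n$, and let $Y_{x,1},\ldots,Y_{x,2n-2}$ be a basis of $\fu_{e_x}$.
Let $V\subset M_q^{2n-1}$ be the $\F_p[G_{\Sigma'}]$-submodule generated by the single vector
$(m_x,Y_{x,1},\ldots,Y_{x,2n-2})$.
The entries of this vector are part of a basis of $M$. So $V$ contains $t^{c_0}M_q^{2n-1}$ by Lemma
\ref{lem:span}, and the image of $H^2_!(V)$ in $H^2_!(M_q)^{2n-1}$ contains all multiples of $t^{c_0}$.
By Proposition \ref{prop:wild}, there is a ramified character $\psi_x\colon G_x\to\F_p$ such that
\begin{equation}\label{eq:psi}
[\psi_xm_x]=0,\qquad[\psi_xY_{x,j}]=t^{c_0}\omega_{x,j}\quad(1\le j\le2n-2).
\end{equation}

By the first equality, there is $\xi\in Z^1(G_{\Sigma'},M_q)$ which restricts to $\psi_xm_x$ at each
$x\in Q$ and to a coboundary at each $v\in\Sigma$.
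Replace $\rho$ by $(1+t^q\xi)\rho$, and the $\rho_v$ for $v\in\Sigma$ by the matching $H_q$-conjugates.
This changes nothing modulo $t^q$.
At $x\in Q$, lift $\psi_x$ to $\Z_p$, and take the lift in $\cX(\psi_x,q)$ given by Proposition \ref{prop:aux}
with $i=q$ and $N_0=e_x$. We obtain a system of order $2q$ on $\Sigma'$ with all depths at most $q$.

By Proposition \ref{prop:aux} and \eqref{eq:psi}, its module $\Obs_q$ is the quotient of $\Obs'_q$ by the
elements $t^{c_0}\omega_{x,j}$. These generate $t^{c-1}\Obs'_q$. Hence $t^{c-1}$ kills $\Obs_q$, and also its
quotient $\Obs_c$.
\end{proof}

\subsection{A rigid lift over $k[[t]]$}
Fix a system as in Proposition \ref{prop:small}. From now on, $\Sigma$ and the $\cX_v$ do not change.

\begin{prop}\label{prop:exact}
There is a lift $\rho_\infty\colon G_\Sigma\to\GL_n(A)$ of $\rb$, with determinant $\delta$ and image $H$,
such that each $\rho_\infty|_{G_v}$ is a regular lift in $\cX_v(A)$, and such that the $A$-module
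\[
\Sel_\infty=\bigl\{z\in Z^1(G_\Sigma,M)\bigm| z|_{G_v}\in Z(\rho_\infty|_{G_v})\text{ for all }v\in\Sigma\bigr\}
\]
has rank at most $d$.
\end{prop}

\begin{proof}
For each $v$, choose a chart $\rt_v$ with $i=q$, with cocycles $z_{v,1},\ldots,z_{v,d}$.
For $m\ge2q$, we construct a homomorphism $\rho^{(m)}\colon G_\Sigma\to\GL_n(A/t^m)$ with determinant $\delta$
and points $u_v\in t^cA^d$, such that $\rho^{(m)}\equiv\rho\pmod{t^q}$ and
$\rho^{(m)}|_{G_v}=\rt_v(u_v)\bmod t^m$. For $m=2q$, take $\rho$ and $u_v=0$.

Given $\rho^{(m)}$, lift it to $\rho^\circ$ modulo $t^{m+1}$ with determinant $\delta$.
Write $\rho^\circ|_{G_v}=(1+t^my_v)\rt_v(u_v)$ with $y_v\in Z^1(G_v,M_1)$, and lift $y_v$ to $Z^1(G_v,M_c)$ by
\eqref{eq:cd}. Since $t^{c-1}\Obs_c=0$ and $Z(\rho_v)$ contains the coboundaries, there are
$z\in Z^1(G_\Sigma,M_c)$ and $w_v\in A^d$ such that
\[
t^{c-1}y_v=z|_{G_v}+\sum_jw_{v,j}z_{v,j}\quad\text{in }Z^1(G_v,M_c).
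\]
Put $\rho^{(m+1)}=(1-t^{m+1-c}z)\rho^\circ$, and replace $u_v$ by $u_v+t^bw_v$, where $b=m+1-c-q$.
The inequalities $m\ge2q\ge4c$ show that $\rho^{(m+1)}$ is a homomorphism and that $b\ge c$.
By Lemma \ref{lem:chart} ii), the local congruences hold modulo $t^{m+1}$.

The $\rho^{(m)}$ and the $u_v$ converge. The limit $\rho_\infty$ satisfies
$\rho_\infty|_{G_v}=\rt_v(u_v)$ with $u_v\in t^cA^d$, and has image $H$ by Lemma \ref{lem:generation}.
By Lemma \ref{lem:chart} i), $\Sel_\infty/t^c$ embeds in $\Sel_c$. So $\Sel_\infty$ is free of rank at most
$\dim_kt^{c-1}\Sel_c$. This dimension equals $d$ by Corollary \ref{cor:count}.
\end{proof}

\subsection{Passage to characteristic $0$}
Let $\cX$ be the product of the $\cX_v$ over $\Lambda$, and $R_{\mathrm{loc}}$ its completed local ring at the
closed point defined by $\rb$. To an artinian local $\Lambda$-algebra $B$ with residue field $k$, attach the set
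of tuples $(\rho,(\rho_v),(g_v))$, where $\rho\colon G_\Sigma\to\GL_n(B)$ is a lift of $\rb$ with determinant
$\delta$, $\rho_v$ is a lift in $\cX_v(B)$, $g_v\in\Ker(\SL_n(B)\to\SL_n(k))$, and
\[
\rho|_{G_v}=g_v\rho_vg_v^{-1}\qquad(v\in\Sigma).
\]
This functor commutes with fiber products. Its tangent space relative to $R_{\mathrm{loc}}$ is $Z^1_!(M_1)$,
which has dimension $h+d$ by Lemma \ref{lem:euler}, where $h=\dim_kH^2_!(M_1)$.
So it is pro-represented by a complete noetherian local $R_{\mathrm{loc}}$-algebra $R$.

Along a small extension of $R_{\mathrm{loc}}$-algebras with kernel $J$, one can lift $\rho$ by \eqref{eq:cd},
and one can lift the $g_v$. The failure of the equations above is then a class in $H^2_!(M_1)\otimes_kJ$,
which vanishes exactly when the tuple lifts. By the usual argument (\cite[\S1.6]{Ma}, \cite[\S4.1]{Ki}),
\begin{equation}\label{eq:presentation}
R\cong R_{\mathrm{loc}}[[y_1,\ldots,y_{h+d}]]/(\varphi_1,\ldots,\varphi_h).
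\end{equation}
The tuple $(\rho_\infty,(\rho_\infty|_{G_v}),(1))$ defines a surjection $R\to A$ of $\Lambda$-algebras.
Let $\fP$ be its kernel.

\begin{prop}\label{prop:flat}
Some minimal prime of $R$ contained in $\fP$ does not contain $p$.
\end{prop}

\begin{proof}
We show that $\dim R_\fP>\dim(R/\varpi)_\fP$.
By regularity, the local ring of $\cX$ at the $K$-point defined by $\rho_\infty$ is flat over
$\Lambda_{(\varpi)}$ and has dimension $1+d\lvert\Sigma\rvert$. By going-down, the prime of $R_{\mathrm{loc}}$
below $\fP$ has at least this height. After a translation, the $y_j$ map to $0$ in $A$.
Krull's theorem and \eqref{eq:presentation} then give
\[
\dim R_\fP\ge1+d\lvert\Sigma\rvert+d.
\]

Put $R'=(R/\varpi)_{\mathrm{red}}$. It is an $A$-algebra with an augmentation to $A$; let $\fP'$ be the kernel.
The dimension of $R'_{\fP'}$ is at most its embedding dimension, which is the rank of
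$\Hom_A(\fP'/\fP'^2,A)$. An element of this module is an $A$-algebra homomorphism
$R'\to A[\varepsilon]/(\varepsilon^2)$ lifting the augmentation.
It is described by cocycles $z$ and $z_v$ with values in $M$, and elements $Y_v\in M$, such that
$z|_{G_v}=z_v+\partial Y_v$. As $R'$ is reduced, $z_v$ is tangent to $(\cX_v\otimes K)_{\mathrm{red}}$, that is,
$z_v\in Z(\rho_\infty|_{G_v})$. So the module embeds in $\Sel_\infty\times M^\Sigma$.
By Proposition \ref{prop:exact}, its rank is at most $d+d\lvert\Sigma\rvert$.
\end{proof}

\begin{lem}\label{lem:roots}
Let $D$ be a complete noetherian local domain of characteristic $0$ with finite residue field, equipped with a
local homomorphism $\Lambda\to D$. Assume that some prime $\fP$ of $D$ contains $p$ but not $T$.
Let $a\in D$ be non-zero. Then, for almost all $m$, there is a local $\cO$-homomorphism
$D\to\overline{\Z}_p$, with image finite over $\cO$, which sends $1+T$ to a primitive $p^m$-th root of unity and
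does not kill $a$.
\end{lem}

\begin{proof}
The normalization of $D$ is finite over $D$ and local, so we may assume that $D$ is normal.
Let $f_m$ be the $p^m$-th cyclotomic polynomial evaluated at $1+T$. It has the form
\[
f_m=T^{e_m}+p(1+Tg_m),\qquad e_m=p^{m-1}(p-1),\quad g_m\in\Z[T].
\]
In particular $f_m\notin\fP$. A height one prime containing $p$ contains $f_m$ if and only if it contains $T$.
There are finitely many such primes, and at each of them $f_m$ has the same order as $p$ once $m$ is large.

Suppose that for two large integers $m<m'$, every height one prime containing $f_m$ or $f_{m'}$ contains $p$.
Then $f_m$ and $f_{m'}$ have the same divisor, so $f_{m'}/f_m$ is a unit of $D$.
Its image in the local domain $D/\fP$ is $T^{e_{m'}-e_m}$, which is not a unit. This is a contradiction.

Hence, for almost all $m$, there is a height one prime $\mathfrak{r}_m$ containing $f_m$ but not $p$.
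These primes are distinct, so almost all of them do not contain $a$.
For such $m$, take a maximal ideal of $(D/\mathfrak{r}_m)[1/pa]$. The quotient of $D$ by its inverse image is a
one-dimensional complete local domain of characteristic $0$, hence is finite over $\cO$.
It remains to embed this quotient in $\overline{\Z}_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Let $D$ be the quotient of $R$ by a minimal prime as in Proposition \ref{prop:flat}, and $\rho_D$ the
resulting lift over $D$. Since $H$ spans $\Mat_n(K)$, there are $\sigma_1,\ldots,\sigma_{n^2}\in G_\Sigma$ such
that
\[
a=\det\bigl(\tr\rho_D(\sigma_i\sigma_j)\bigr)_{i,j}
\]
is non-zero modulo $\fP$. For large $m$, Lemma \ref{lem:roots} specializes $\rho_D$ to a lift $\rho$ over
$\overline{\Z}_p$. It is irreducible because $a$ has non-zero image.
At $v\in S$, it has the required inertial type by Proposition \ref{prop:type}.
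Suppose that $p^m$ exceeds all the powers $q$ occurring in the auxiliary conditions.
Then each $\lambda$ specializes to a non-trivial root of unity, so $\rho(I_x)$ is finite for
$x\in\Sigma\setminus S$. Finally, $\rho(I_{x_0})$ has order $p^m$, so different $m$ give non-isomorphic lifts.
\end{proof}

\section{Automorphy}
\subsection{Proof of Theorem \ref{thm:main}}
We use the following two results. Let $U$ be a non-empty open subset of $C$.
\begin{itemize}
\item By Crew \cite{Cr} and Tsuzuki \cite{Ts}, the continuous $\overline{\Q}_p$-representations of $\pi_1(U)$
under which all inertia groups have finite image are equivalent to the overconvergent unit-root
$F$-isocrystals on $U$ with coefficients in $\overline{\Q}_p$ (see \cite[\S2]{Ko} for these coefficients).
We normalize the equivalence so that it preserves Frobenius eigenvalues. It preserves irreducibility,
since subobjects of unit-root objects are unit-root.
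\item By Abe \cite[Theorem 4.2.2]{Abe}, the irreducible overconvergent $F$-isocrystals of rank $n$ on $U$ with
coefficients in $\overline{\Q}_p$ and determinant of finite order correspond bijectively to the cuspidal
automorphic representations of $\GL_n(\mathbb{A}_F)$ which are unramified on $U$ and have central character of
finite order. Frobenius eigenvalues correspond to Satake parameters.
\end{itemize}

Clearly (b) implies (a). For $n=1$, the Teichm\"uller lift satisfies (b).
Assume $n\ge2$ and (a), and let $r_v$ be a local lift with finite image of inertia.
The character $\delta/\det r_v$ takes values in the principal units, so it has a unique $n$-th root with values
there. After twisting by this root, $\det r_v=\delta$ and $r_v(I_v)$ is still finite.
Theorem \ref{thm:lifting} now gives (b).

A lift as in (b) corresponds to a cuspidal representation by the two results above, so $\rb$ is automorphic.

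Conversely, let $\rb$ be irreducible and automorphic by means of $\pi$.
On some $U$, the Frobenius eigenvalues of the isocrystal attached to $\pi$ are $p$-adic units at all closed
points. This isocrystal is therefore unit-root, and comes from a representation $\rho$ under which all inertia
groups have finite image. By the Chebotarev and Brauer--Nesbitt theorems, the reduction of any stable lattice
in $\rho$ is isomorphic to $\rb$. Hence (b) holds. \qed

\subsection{The local obstruction}
Corollary \ref{cor:main} follows from Theorem \ref{thm:main} and the next proposition.

\begin{prop}\label{prop:local}
Let $\overline{r}\colon G_v\to\GL_n(\overline{\F}_p)$ be a continuous representation.
\begin{itemize}
\item[i)] If $\overline{r}$ is tamely ramified, it has a lift with finite image of inertia.
\item[ii)] Let $n=2$ and $p$ be odd. Then $\overline{r}$ has such a lift if and only if $\overline{r}(P_v)$ has
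order at most $p$ and $G_v$ acts on it through $\{\pm1\}$.
\end{itemize}
\end{prop}

\begin{proof}
i) The group $J=\overline{r}(I_v)$ has order prime to $p$, and $\overline{r}$ factors through
$J\rtimes\widehat{\Z}$. The given representation of $J$ lifts to characteristic $0$.
The matrix $\overline{r}(\Frob_v)$ intertwines it with its conjugate by $\Frob_v$, and intertwiners lift by
averaging over $J$. This gives a lift of $\overline{r}$ factoring through $J\rtimes\widehat{\Z}$.

ii) Let $r$ be a lift with finite image of inertia. As $p$ is odd, the finite $p$-group $r(P_v)$ acts by two
characters $\chi_1,\chi_2$, which are permuted by $G_v$. Put $\chi=\chi_1/\chi_2$.
Elements of $\Ker\chi$ act by scalars of $p$-power order, which reduce to $1$.
So $\overline{r}(P_v)$ is a $G_v$-equivariant quotient of the cyclic group $\chi(P_v)$, on which $G_v$ acts
through $\{\pm1\}$. Unipotent elements of $\GL_2(\overline{\F}_p)$ have order at most $p$.
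Thus the condition is necessary.

For the converse, by i) we may assume that $\overline{r}(P_v)$ has order $p$.
After conjugation and twisting by a character, we have
\[
\overline{r}=\begin{pmatrix}\eta&b\\0&1\end{pmatrix},\qquad\eta^2=1,\quad b(P_v)=\F_p.
\]
An $\F_p$-linear retraction $\overline{\F}_p\to\F_p$ splits the cocycle $b$ as $b_0+b_1$, where $b_0$ has values
in $\F_p$ and $b_1$ factors through $G_v/P_v$. The group $H^1(G_v/P_v,\overline{\F}_p(\eta))$ is spanned by
$\nu$ if $\eta=1$, and vanishes otherwise. Let $\zeta$ be a primitive $p$-th root of unity.

If $\eta=1$, choose $\beta\in\overline{\Z}_p$ such that $\beta\nu$ reduces to $b_1$, and put
$N=\left(\begin{smallmatrix}\zeta-1&1\\0&0\end{smallmatrix}\right)$. The matrix $1+N$ has order $p$, and
$g\mapsto(1+N)^{b_0(g)}(1+\beta N)^{\nu(g)}$ is a lift of the required kind.

If $\eta\neq1$, we may assume $b_1=0$, so that the image of $\overline{r}$ is dihedral of order $2p$.
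Put $\alpha=(\zeta+\zeta^{-1})/2$. The matrices
$\left(\begin{smallmatrix}-1&0\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}-\alpha&1\\1-\alpha^2&\alpha\end{smallmatrix}\right)$ are involutions, and their
product has eigenvalues $\zeta^{\pm1}$. They generate a dihedral group of order $2p$ which reduces
isomorphically onto the image of $\overline{r}$.
\end{proof}

\begin{exa}\label{exa:Drinfeld}
Let $p$ be odd and $q=p^f$. The group $\SL_2(\F_q)$ acts on the curve $xy^q-x^qy=1$ over $\F_q$, and the
quotient is the affine line. We obtain an irreducible representation $\rb\colon G_F\to\SL_2(\F_q)$ of a rational
function field $F$, ramified only at infinity. The image of the decomposition group there is a Borel subgroup,
and so is that of inertia. Thus the image of wild inertia is the additive group $\F_q$, and the decomposition
group acts on it through the squares in $\F_q^\times$.
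By Corollary \ref{cor:main} ii), $\rb$ is automorphic if and only if $q=3$ or $q=5$.
\end{exa}

\end{document}
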